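\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}

\title[Calder\'on commutators for nonlocal operators]
{Calder\'on commutators for nonlocal operators\\ and the double commutator criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42B20, 47D07; Secondary 47B47, 31C25, 33C52}
\keywords{Calder\'on commutator, Markov semigroups, nonlocal Dirichlet forms, Dunkl Laplacian, operator square root}

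\begin{document}

\begin{abstract}
Let $e^{-tL}$ be a symmetric Markov semigroup, local or nonlocal, and let $b$ be a real function. We prove that
$$
 \bigl\|[L^{1/2},b]\bigr\|_{L^p\to L^p}\leq C\,\frac{p^2}{p-1}\,\bigl\|[[L,b],b]\bigr\|_{L^p\to L^p}^{1/2},
 \qquad 1<p<\infty,
$$
with an absolute constant $C$. No metric, doubling condition, kernel estimate or chain rule is assumed. For $p=2$
the semigroup need only preserve positivity, and there is a converse: the square root of the norm of the double
commutator is comparable to the supremum of $\|[(L+V)^{1/2},b]\|$ over all bounded potentials with $L+V\geq0$. As
applications, we bound the Calder\'on commutator of the Dunkl Laplacian in terms of the carr\'e du champ of its
symbol, uniformly in the dimension, the root system and the multiplicity, and we show that the square root of a
discrete magnetic Schr\"odinger operator is a Lipschitz function of the magnetic potential. The estimate fails
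without positivity, and it has no weak type $(1,1)$ counterpart.
\end{abstract}

\maketitle

\section{Introduction}

Calder\'on's theorem \cite{Calderon} asserts that the commutator
$$
 [(-\Delta)^{1/2},b]f=(-\Delta)^{1/2}(bf)-b(-\Delta)^{1/2}f
$$
is bounded on $L^p(\R^N)$, $1<p<\infty$, whenever $b$ is Lipschitz. It led to the theorem of Coifman, McIntosh and
Meyer on the Cauchy integral \cite{CMM} and to the $T1$ theorem \cite{DavidJourne}. Its statement involves only a
square root and a multiplication operator, but it is not a general fact about Hilbert space. McIntosh
\cite{McIntosh} found self-adjoint operators $A$ and $B$ for which $[A,B]$ is bounded and $[|A|,B]$ is not.

Extensions of the theorem have therefore drawn on the geometry of the underlying space. Examples are the results of
Murray on fractional derivatives \cite{Murray} and of Chen, Ding and Hofmann on divergence form operators
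\cite{ChenDingHofmann}. Our starting point is the recent work of Han, Lee, Li, Sawyer and Wu \cite{HLLSW} on the
Dunkl Laplacian $\Delta_\kappa$, a differential-difference operator attached to a finite reflection group $G$. They
prove that $[(-\Delta_\kappa)^{1/2},b]$ is bounded on $L^p$ when $b$ is Lipschitz and $G$-invariant. Their proof
uses refined heat-kernel bounds and a $T1$ theorem for the orbit distance, and their constants depend on the
dimension, the root system and the multiplicity.

The Dunkl Laplacian is nonlocal. This raises the question of what Calder\'on's theorem requires of a nonlocal
operator, and of what should replace the Lipschitz condition. We show that positivity of the heat semigroup is all
that is required on $L^2$, and that the right condition on the symbol is the boundedness of one explicit positive
operator.

Let $(X,\mu)$ be a $\sigma$-finite standard Borel space and let $L\geq0$ be self-adjoint on $L^2(\mu)$. Write
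$$
 D=L^{1/2},\qquad \F=\operatorname{Dom}(D),\qquad \E(f,g)=\langle Df,Dg\rangle,\qquad \E(f)=\E(f,f).
$$
We call $L$ a \emph{positive generator} if $e^{-tL}f\geq0$ whenever $f\geq0$. We call it a \emph{Markov generator}
if, in addition, $e^{-tL}f\leq1$ whenever $0\leq f\leq1$. Conservation of mass is not required. A \emph{symbol} is
a bounded real function $b$ with $b\F\subset\F$, identified with the corresponding multiplication operator. The
boundedness of $b$ only makes the commutators well defined, and $\|b\|_\infty$ appears in none of the theorems. The
double commutator $K_b=-\frac12[[L,b],b]$ is the form
\begin{equation}\label{eq:K}
 K_b(f,g)=\E(bf,bg)-\tfrac12\E(b^2f,g)-\tfrac12\E(f,b^2g),\qquad f,g\in\F .
\end{equation}
Let $p'=p/(p-1)$, and let $\|K_b\|_p\in[0,\infty]$ be the supremum of $|K_b(f,g)|$ over $f,g\in\F$ with
$\|f\|_p\leq1$ and $\|g\|_{p'}\leq1$.

In concrete cases $K_b$ can be read off from $L$. For the Laplacian it is multiplication by $|\nabla b|^2$. For a
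jump operator $Lf(x)=\int(f(x)-f(z))\,q(x,dz)$ it is the positive operator
$$
 K_bf(x)=\frac12\int\bigl(b(x)-b(z)\bigr)^2f(z)\,q(x,dz).
$$
In both cases $K_b1$ is the carr\'e du champ $\Gamma(b)$. By contrast, the kernel of $[D,b]$ is antisymmetric and
is seldom explicit.

Our first result holds for every Markov generator.

\begin{theorem}\label{thm:Lp}
There is an absolute constant $C$ such that, for every Markov generator $L$, every symbol $b$ and every
$1<p<\infty$,
$$
 \|[L^{1/2},b]f\|_p\leq C\,pp'\,\|K_b\|_p^{1/2}\,\|f\|_p,\qquad f\in\F\cap L^p(\mu).
$$
\end{theorem}

By Lemma~\ref{lem:gamma}, $\|K_b\|_p\leq\|\Gamma(b)\|_\infty$. A bounded carr\'e du champ is therefore sufficient
for all $p$ at once. The theorem applies, with the same constant, to weighted graphs, to symmetric L\'evy
operators, and to diffusions with jumps. Applied to the Markov generator $L^{2s}$, it also bounds $[L^s,b]$ for
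$0<s<1/2$ in terms of the double commutator of $L^{2s}$. The Hilbert transform shows that the order $pp'$ cannot be
improved.

The form $K_b$ does not change when a potential is added to $L$. Our second result shows that $K_b$ measures
exactly the size of the Calder\'on commutators of this family of operators. The potentials may change sign, and the
semigroups need not be bounded on any space other than $L^2$.

\begin{theorem}\label{thm:L2}
There is an absolute constant $C$ such that, for every positive generator $L$ and every symbol $b$,
$$
 \|K_b\|_2^{1/2}\leq\sup_V\,\bigl\|[(L+V)^{1/2},b]\bigr\|_{L^2\to L^2}\leq C\,\|K_b\|_2^{1/2}.
$$
The supremum is taken over all real $V\in L^\infty(\mu)$ with $L+V\geq0$.
\end{theorem}

On a finite set the upper bound is a matrix inequality. If $A$ is positive semidefinite with nonpositive
off-diagonal entries, and $B$ is real and diagonal, then
$$
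 \|[A^{1/2},B]\|^2\leq C\,\|[[A,B],B]\|,
$$
with $C$ independent of the size of the matrices.

We return to the Dunkl setting. Let $R\subset\R^N$ be a root system with $\|\alpha\|^2=2$, let $\sigma_\alpha$ be its
reflections, and let $\kappa\geq0$ be a multiplicity function. The Dunkl measure is
$d\omega=\prod_{\alpha\in R}|\langle\alpha,x\rangle|^{\kappa(\alpha)}dx$, and the carr\'e du champ of
$\Delta_\kappa$ is
$$
 \Gamma_\kappa(b)(x)=|\nabla b(x)|^2+\frac12\sum_{\alpha\in R}\kappa(\alpha)
 \frac{(b(x)-b(\sigma_\alpha x))^2}{\langle\alpha,x\rangle^2}.
$$

\begin{corollary}\label{cor:dunkl}
Let $b:\R^N\to\R$ be Lipschitz and let $1<p<\infty$. Then
$$
 \bigl\|[(-\Delta_\kappa)^{1/2},b]\bigr\|_{L^p(d\omega)\to L^p(d\omega)}
 \leq C\,pp'\,\|\Gamma_\kappa(b)\|_\infty^{1/2}
 \leq C\,pp'\Bigl(1+\sum_{\alpha\in R}\kappa(\alpha)\Bigr)^{1/2}\Lip(b),
$$
where $C$ is absolute. If $b$ is $G$-invariant, the bound is $Cpp'\Lip(b)$. The same estimates hold with
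$-\Delta_\kappa+V$ in place of $-\Delta_\kappa$ if $0\leq V\in L^\infty$. For $p=2$ they hold for every real
$V\in L^\infty$ with $-\Delta_\kappa+V\geq0$.
\end{corollary}

Combined with the factorization in \cite[Theorem~1.1]{HLLSW}, this bounds the commutators
$[M_b,T_i\mathcal R_j]$ of that paper on $L^2(d\omega)$ by an absolute multiple of $\Lip(b)$, for $G$-invariant
$b$. For the Dunkl Riesz transforms themselves, dimension-free estimates are due to Hejna \cite{Hejna} and to
D'Emilio and Wick \cite{DEmilioWick}.

Since Theorem~\ref{thm:L2} places no restriction on the space, it can be applied on an auxiliary space with extra
variables. This turns it into a nonlinear estimate. For a Hermitian matrix $A$, let $A^\circ$ be the matrix with the
same diagonal and with off-diagonal entries $-|A_{jk}|$. The condition $A^\circ\geq0$ holds for every magnetic
Laplacian on a finite weighted graph, with or without a nonnegative potential.

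\begin{corollary}\label{cor:magnetic}
Let $A$ be a Hermitian matrix with $A^\circ\geq0$, let $\theta$ be a real antisymmetric matrix of the same size, and
put $A^\theta_{jk}=e^{i\theta_{jk}}A_{jk}$. Then $A$ and $A^\theta$ are positive semidefinite, and
$$
 \bigl\|(A^\theta)^{1/2}-A^{1/2}\bigr\|\leq C\,\bigl\|\bigl(\theta_{jk}^2|A_{jk}|\bigr)_{j,k}\bigr\|^{1/2}
$$
in operator norm, with an absolute constant $C$.
\end{corollary}

The results closest in spirit are the recent geometry-free bounds for Riesz transforms. Ouyang, Spector and
Stockdale \cite{OSS} obtained a dimension-free weak type $(1,1)$ estimate on $\R^N$. Chen, Jiang, Li and Li
\cite{CJLL} extended it to complete manifolds, and Wang \cite{Wang} treated graphs. Those proofs use an obstacle
problem and pass through the endpoint $p=1$. That route is closed here: Proposition~\ref{prop:weak} shows that the
commutator has no universal weak type $(1,1)$ bound.

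We write the commutator as an integral of the current $u\,\delta v-v\,\delta u$ of two Poisson extensions, taken
over all jumps and all heights $y$. Harmonic extension is a classical approach to commutators; see
\cite{Calderon,LenzmannSchikorra}. Heights smaller than the jump of $b$ are controlled directly by $K_b$. The
remaining integral is decomposed according to the level sets of $u$, which take the place of dyadic cubes. On one
level the main term is the gradient of a vertical primitive. We bound its energy by pairing $L^1$ with $L^\infty$,
in the manner of Wente's inequality \cite{Wente}, and this replaces kernel regularity.

Jumps cause two further difficulties. First, there is no chain rule, and a single jump may cross many levels. One
convex functional of $u$ pays for all the resulting errors. Second, the boundedness of $K_b$ gives no pointwise
bound on $\Gamma(b)$. We distribute each jump between its two endpoints so that every point receives a bounded
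share, and we arrange the product rules so that only this share is used.

Section~\ref{sec:prelim} recalls the maximal inequalities and approximates $L$ by bounded generators.
Section~\ref{sec:level} contains the estimates on a level set. Section~\ref{sec:bounded} proves the commutator
inequality for bounded generators, and Section~\ref{sec:main} deduces Theorems~\ref{thm:Lp} and~\ref{thm:L2}. The
corollaries are proved in Section~\ref{sec:appl}. Section~\ref{sec:sharp} shows that positivity and the restriction
$p>1$ are both needed.

\section{Preliminaries}\label{sec:prelim}

The letter $C$ and the sign $\lesssim$ always refer to absolute constants. We use the elementary theory of Dirichlet
forms as in \cite[Chapter~I]{BouleauHirsch}. In particular, $\F$ is stable under $f\mapsto|f|$ when $L$ is a positive
generator. When $L$ is a Markov generator, Lipschitz functions vanishing at $0$ act on $\F$, the space
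$\F\cap L^\infty$ is an algebra, and the truncations of $f\in\F$ converge to $f$ in the graph norm of $D$.

\subsection{Maximal functions and subordination}

Let $L$ be a Markov generator. Put $\M f=\sup_te^{-tL}|f|$, where $t$ runs over the nonnegative dyadic rationals.
Rota's dilation theorem and Doob's inequality \cite[Chapter~IV]{Stein} give
\begin{equation}\label{eq:max}
 \|\M f\|_p\leq p'\|f\|_p,\qquad 1<p<\infty.
\end{equation}
Conservation of mass is not needed for this, because $e^{-tL}$ is dominated by the symmetric conservative operator
$e^{-tL}+(1-e^{-tL}1)$. By strong continuity, $e^{-tL}|f|\leq\M f$ almost everywhere for every $t\geq0$.

The Poisson semigroup is
\begin{equation}\label{eq:sub}
 P_y=e^{-yD}=\int_0^\infty e^{-tL}\,\pi_y(t)\,dt,\qquad
 \pi_y(t)=\frac{y}{2\sqrt\pi}\,t^{-3/2}e^{-y^2/4t}.
\end{equation}
Write $P^*f=\sup_{y>0}P_y|f|$, so that $P^*f\leq\M f$. The density $\pi_y$ has the decreasing majorant
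$Cy(t+y^2)^{-3/2}$, whose integral does not depend on $y$. The Hopf--Dunford--Schwartz maximal ergodic theorem
\cite[Section~VIII.7]{DunfordSchwartz} therefore gives
\begin{equation}\label{eq:weak}
 \mu\{P^*f>s\}\lesssim\|f\|_1/s,\qquad s>0.
\end{equation}

We have $y\partial_y\pi_y=(1-y^2/2t)\pi_y$ and $\int_0^\infty(1-y^2/2t)^2\pi_y\,dt=2$. If $0\leq g\leq1$, then
$(e^{-tL}g)^2\leq e^{-tL}g$, and Cauchy--Schwarz in \eqref{eq:sub} yields
\begin{equation}\label{eq:vertical}
 (y\,\partial_yP_yg)^2\leq2P_yg .
\end{equation}

\subsection{Elementary generators}

We call $L$ \emph{elementary} if $L=\Lambda(I-\Pi)$, where $\Lambda>0$ and $\Pi$ is a symmetric positivity
preserving operator with $\Pi1\leq\rho$ for some constant $\rho<1$. Such an $L$ is a Markov generator. Since $X$ is
standard Borel, $\Pi$ is given by a kernel $\Pi(x,dx^+)$ with $\Pi(x,X)\leq\rho$ for every $x$.

The operators $D$ and $P_y$ are then convergent power series in $\Pi$. If $f$ is bounded and integrable, $P_yf(x)$ is
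smooth in $y\geq0$ for every $x$. All its $y$-derivatives decay exponentially, both in $L^1$ and uniformly. This
justifies the differentiations, integrations by parts and uses of Fubini's theorem below. None of our estimates
depends on $\Lambda$ or $\rho$.

Adjoin to $X$ a point $\dagger$ at which all functions vanish, and put
$$
 q(x,\cdot)=\Lambda\Pi(x,\cdot)+\Lambda\bigl(1-\Pi(x,X)\bigr)\varepsilon_\dagger,\qquad x\in X,
$$
where $\varepsilon_\dagger$ is the unit mass at $\dagger$. Let $\nu$ be the symmetric measure on
$(X\cup\{\dagger\})^2\setminus\{(\dagger,\dagger)\}$ that equals $\mu(dx)q(x,dx^+)$ on $\{x\in X\}$. We refer to pairs
$(x,x^+)$ as edges. In an integral over edges we write
$$
 a=a(x),\qquad a^+=a(x^+),\qquad \delta a=a^+-a,\qquad \bar a=\tfrac12(a+a^+).
$$
For real functions $a$ and $c$,
\begin{equation}\label{eq:form}
 La(x)=-\int\delta a\;q(x,dx^+),\qquad \E(a,c)=\frac12\int\delta a\,\delta c\,d\nu,
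\end{equation}
and
\begin{equation}\label{eq:product}
 \delta(ac)=\bar a\,\delta c+\bar c\,\delta a=a\,\delta c+c\,\delta a+\delta a\,\delta c .
\end{equation}
The double commutator is the positivity preserving operator given by
\begin{equation}\label{eq:Kkernel}
 \langle K_ba,c\rangle=\frac12\int(\delta b)^2a^+c\,d\nu .
\end{equation}

\subsection{Approximation and the double commutator}

Let $L$ be a positive generator. For $\lambda\geq1$ put $J_\lambda=(\lambda+L)^{-1}$ and
\begin{equation}\label{eq:yosida}
 L_\lambda=\lambda+\lambda^{-1}-\lambda^2J_\lambda=(\lambda+\lambda^{-1})(I-\Pi_\lambda),\qquad
 \Pi_\lambda=\frac{\lambda^2}{\lambda^2+1}\,\lambda J_\lambda .
\end{equation}
If $L$ is a Markov generator, then $L_\lambda$ is elementary. In general $L_\lambda$ is the function
$\lambda s/(\lambda+s)+\lambda^{-1}$ of $L$, so
\begin{equation}\label{eq:conv}
 L_\lambda^{1/2}f\longrightarrow Df\quad\text{in }L^2\text{ as }\lambda\to\infty,\qquad f\in\F .
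\end{equation}
The double commutator of $L_\lambda$ is $K_b^\lambda=\frac12\lambda^2[[J_\lambda,b],b]$. It preserves positivity,
since its kernel is $\frac12\lambda^2(\delta b)^2$ times that of $J_\lambda$. By \eqref{eq:K} and \eqref{eq:conv},
\begin{equation}\label{eq:Kconv}
 \langle K_b^\lambda f,g\rangle\longrightarrow K_b(f,g),\qquad f,g\in\F .
\end{equation}

The next lemma makes this convergence uniform. Its first step is Glaeser's inequality for nonnegative $C^2$
functions \cite{Glaeser}.

\begin{lemma}\label{lem:yosida}
If $\|K_b\|_2<\infty$, then $\|K_b^\lambda\|_2\leq2\|K_b\|_2$ for all $\lambda\geq1$. Moreover, $K_b^\lambda$
converges in the weak operator topology of $L^2$ to the bounded operator defined by $K_b$.
\end{lemma}

\begin{proof}
Write $M^2=\|K_b\|_2$ and $J=J_\lambda$. By the closed graph theorem, $b$ is bounded on $\F$, and hence on its dual
$\F^*$. Thus $A=[L,b]$ and $K_b=-\frac12[A,b]$ are bounded maps from $\F$ to $\F^*$.

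For $\psi\in\F$, the function $e(\xi)=\E(e^{i\xi b}\psi)$ is smooth and nonnegative on $\R$. It satisfies
$$
 e'(0)=\langle iA\psi,\psi\rangle,\qquad
 e''(\xi)=2K_b(e^{i\xi b}\psi,e^{i\xi b}\psi)\leq2M^2\|\psi\|_2^2 .
$$
Hence $0\leq e(0)+\xi e'(0)+\xi^2M^2\|\psi\|_2^2$ for all $\xi$, and
$$
 |\langle iA\psi,\psi\rangle|\leq2M\|\psi\|_2\,\E(\psi)^{1/2}
 \leq M\lambda^{-1/2}\bigl(\lambda\|\psi\|_2^2+\E(\psi)\bigr).
$$
Since $iA$ is symmetric, this says that $\|J^{1/2}AJ^{1/2}\|\leq M\lambda^{-1/2}$. Applying the identity
$[J,b]=-JAJ$ twice, we find
$$
 K_b^\lambda=\lambda^2\bigl(JK_bJ+JAJAJ\bigr).
$$
As $\|J\|\leq1/\lambda$, each of the two terms contributes at most $M^2$. The weak convergence now follows from
\eqref{eq:Kconv} and the density of $\F$.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $L$ be a Markov generator and suppose that $\|K_b\|_p<\infty$. Then $\|K_b\|_2\leq\|K_b\|_p$, and the bounded
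operator $K_b$ on $L^2$ satisfies
$$
 |\langle K_bf,g\rangle|\leq\|K_b\|_p\|f\|_p\|g\|_{p'},\qquad f\in L^2\cap L^p,\quad g\in L^2\cap L^{p'}.
$$
\end{lemma}

\begin{proof}
For $t>0$, the symmetric form $K_b(e^{-tL}f,e^{-tL}g)$ defines a bounded operator on $L^2$. Its norm on $L^p$ and on
$L^{p'}$ is at most $\|K_b\|_p$. By the Riesz--Thorin theorem, so is its norm on $L^2$. Letting $t\to0$ with
$f,g\in\F$ gives the first assertion. Letting $t\to0$ with $f,g\in L^2$ then gives the second.
\end{proof}

The hypothesis of the following lemma is the usual weak formulation of $\Gamma(b)\leq M^2$.

\begin{lemma}\label{lem:gamma}
Let $L$ be a Markov generator and let $b\in\F\cap L^\infty$ be real. Suppose that
$$
 \E(bh,b)-\tfrac12\E(h,b^2)\leq M^2\|h\|_1\qquad\text{for all }0\leq h\in\F\cap L^\infty .
$$
Then $b$ is a symbol, and $\|K_b\|_p\leq M^2$ for all $1<p<\infty$.
\end{lemma}

\begin{proof}
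Let $\nu_\lambda$ be the edge measure of $L_\lambda$. By \eqref{eq:form}, \eqref{eq:product} and \eqref{eq:conv}, the
left side of the hypothesis equals $\lim_\lambda\frac12\int\bar h(\delta b)^2d\nu_\lambda$. Let
$f\in\F\cap L^\infty$ be real. Taking $h=f^2$ and using \eqref{eq:product}, we get
$$
 \E(bf)^{1/2}\leq\|b\|_\infty\E(f)^{1/2}+M\|f\|_2 .
$$
By truncation, $b\F\subset\F$. Next let $f,g\in\F\cap L^\infty$ and $h=|f|^p/p+|g|^{p'}/p'$. Young's inequality in
\eqref{eq:Kkernel} and the symmetry of $\nu_\lambda$ give
$|\langle K_b^\lambda f,g\rangle|\leq\frac12\int\bar h(\delta b)^2d\nu_\lambda$. Hence
$|K_b(f,g)|\leq M^2\|h\|_1$. Truncation extends this to all $f,g\in\F$.
\end{proof}

\section{Estimates on a level set}\label{sec:level}

In this section $L$ is elementary. Let $f\geq0$ and $g$ be real, bounded and integrable, and write
$$
 u(x,y)=P_yf(x),\qquad v(x,y)=P_yg(x),\qquad m=\|f\|_1 .
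$$
With $\cL=\partial_y^2-L$ we have $\cL u=\cL v=0$. We assume that
\begin{equation}\label{eq:H}
 v^2+y^2v_y^2\leq1+u\qquad\text{on }X\times[0,\infty).
\end{equation}
We estimate $u$ and $v$ in the region where $u$ is of order one. The symbol plays no part until the next section.

\subsection{Smooth functions of the Poisson extension}

For $s,t\geq0$ put
$$
 Q(s,t)=\frac{(s-t)^2}{(1+s)(1+t)} .
$$
One checks directly that
\begin{equation}\label{eq:cross}
 1+s\lesssim Q(s,t)\qquad\text{if }t\in[1,4]\text{ and }s\notin(\tfrac12,8).
\end{equation}

\begin{lemma}\label{lem:budget}
We have
\begin{equation}\label{eq:budget}
 \int_0^\infty y\left[\int\frac{u_y^2}{(1+u)^2}\,d\mu+\frac12\int Q(u,u^+)\,d\nu\right]dy\leq m .
\end{equation}
If $\gamma$ is a $C^2$ function supported in $[\frac14,16]$ and $\psi=\gamma(u)$, then
\begin{equation}\label{eq:cutoff}
 \int_0^\infty y\left[\int(1+u)\bigl(\psi_y^2+|\cL\psi|\bigr)\,d\mu+\int(1+u+u^+)(\delta\psi)^2\,d\nu\right]dy
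 \leq C_\gamma m,
\end{equation}
where $C_\gamma$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
Let $B(y)=\int(u-\log(1+u))\,d\mu$. Since $u_{yy}=Lu$,
$$
 B''(y)=\int\frac{u_y^2}{(1+u)^2}\,d\mu+\E\Bigl(u,\frac u{1+u}\Bigr).
$$
By \eqref{eq:form}, this is the bracket in \eqref{eq:budget}. As $\int_0^\infty yB''\,dy=B(0)\leq m$, the first
estimate follows.

We claim that, for all $s,t\geq0$,
\begin{equation}\label{eq:taylor}
 (1+s+t)\bigl(\gamma(t)-\gamma(s)\bigr)^2+(1+s)\bigl|\gamma(t)-\gamma(s)-\gamma'(s)(t-s)\bigr|\leq C_\gamma Q(s,t).
\end{equation}
The left side vanishes if $\min(s,t)>16$. If $\max(s,t)\leq32$, the claim is Taylor's formula. In the remaining
case $Q(s,t)\gtrsim1+s+t$, while the left side is at most $C_\gamma(1+s+t)$, because $\gamma'(s)=0$ for $s>16$. This
proves \eqref{eq:taylor}. Finally, $\cL u=0$ gives
$$
 \cL\psi=\gamma''(u)u_y^2+\int\bigl[\gamma(u^+)-\gamma(u)-\gamma'(u)\,\delta u\bigr]\,q(x,dx^+).
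$$
Thus \eqref{eq:cutoff} follows from \eqref{eq:budget} and \eqref{eq:taylor}.
\end{proof}

\subsection{A Caccioppoli inequality}

Let $X_y=\{x\in X:\frac12\leq u(x,y)\leq8\}$, and let $N_y$ be the set of edges with at least one endpoint in $X_y$.

\begin{lemma}\label{lem:cacc}
We have
$$
 \int_0^\infty\left[\int_{X_y}\bigl(yv_y^2+y^3v_{yy}^2\bigr)\,d\mu
 +\int_{N_y}\bigl(y(\delta v)^2+y^3(\delta v_y)^2\bigr)\,d\nu\right]dy\lesssim m .
$$
\end{lemma}

\begin{proof}
Fix a smooth function $0\leq\gamma\leq1$, supported in $[\frac14,16]$ and equal to one on $[\frac12,8]$. Put
$\psi=\gamma(u)$ and $\chi=\psi^2$. The estimate \eqref{eq:cutoff} applies to both. Let $h$ be $v$ or $v_y$, so that
$h_{yy}=Lh$, and let $B(y)=\int\chi h^2d\mu$. Writing $\chi_{yy}=\cL\chi+L\chi$ and using \eqref{eq:form} and
\eqref{eq:product}, we obtain
\begin{align*}
 \tfrac12B''={}&\int\chi h_y^2\,d\mu+\frac12\int\bar\chi(\delta h)^2d\nu\\
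 &+2\int\chi_yhh_y\,d\mu+\int\bar h\,\delta\chi\,\delta h\,d\nu+\frac12\int h^2\cL\chi\,d\mu .
\end{align*}
Since $\chi_y=2\psi\psi_y$, $\delta\chi=2\bar\psi\,\delta\psi$ and $\bar\psi^2\leq\bar\chi$,
$$
 2|\chi_yhh_y|\leq\tfrac12\chi h_y^2+8\psi_y^2h^2,\qquad
 |\bar h\,\delta\chi\,\delta h|\leq\tfrac14\bar\chi(\delta h)^2+4\bar h^2(\delta\psi)^2 .
$$
Therefore
\begin{equation}\label{eq:cacc}
 \int\chi h_y^2\,d\mu+\frac12\int\bar\chi(\delta h)^2d\nu
 \leq B''+\int h^2\bigl(16\psi_y^2+|\cL\chi|\bigr)d\mu+8\int\bar h^2(\delta\psi)^2d\nu .
\end{equation}

Take $h=v$ and integrate \eqref{eq:cacc} against $y\,dy$. By \eqref{eq:H} and \eqref{eq:cutoff}, the last two terms
contribute $O(m)$. The first contributes $B(0)\leq17\,\mu\{f\geq\frac14\}\lesssim m$.

Now take $h=v_y$ and integrate against $y^3dy$. The last two terms again contribute $O(m)$, because
$y^2v_y^2\leq1+u$. The first contributes $6\int_0^\infty y\int\chi v_y^2\,d\mu\,dy$, which is $O(m)$ by the preceding
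step. It remains to note that $\chi=1$ on $X_y$ and $\bar\chi\geq\frac12$ on $N_y$.
\end{proof}

\subsection{Vertical primitives}

Fix once and for all a smooth function $\beta\geq0$, supported in $[1,4]$, such that
\begin{equation}\label{eq:partition}
 \sum_{k\in\mathbb Z}2^k\beta(2^{-k}s)=s,\qquad s\geq0 .
\end{equation}
One may take $\beta(s)=s\eta(s)$, where $\eta$ generates a dyadic partition of unity. Put $\phi=\beta(u)$. At height
$y$, the functions $\phi$ and $\phi_y$ vanish outside $X_y$, and $\bar\phi$ and $\delta\phi$ vanish outside $N_y$. By
\eqref{eq:H},
\begin{equation}\label{eq:sup}
 |\phi v|+|y\phi v_y|\lesssim1 .
\end{equation}

The cancellation between different heights is contained in the next lemma.

\begin{lemma}\label{lem:primitive}
The functions
$$
 F_0=\int_0^\infty\phi v\,dy,\qquad F_1=\int_0^\infty y\phi v_y\,dy
$$
satisfy $\E(F_0)+\E(F_1)\lesssim m$.
\end{lemma}

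\begin{proof}
Let $w$ be $v$ or $yv_y$, and put $z=\phi w$, $Z(y)=\int_0^yz\,dt$ and $F=Z(\infty)$. Since
$\frac d{dy}\E(Z)=2\langle Lz,Z\rangle$ and $Lz=z_{yy}-\cL z$, an integration by parts gives
\begin{equation}\label{eq:wente}
 \E(F)=\|z(\cdot,0)\|_2^2-2\int_0^\infty\langle\cL z,Z\rangle\,dy .
\end{equation}
By \eqref{eq:sup}, we have $\|z(\cdot,0)\|_2^2\lesssim\mu\{f\geq1\}\leq m$ and $|Z|\lesssim y$. By
\eqref{eq:product},
$$
 \cL z=w\,\cL\phi+2\phi_yw_y+\int\delta\phi\,\delta w\;q(x,dx^+)+\phi\,\cL w .
$$
The first three terms contribute to \eqref{eq:wente} at most a constant times
$$
 \int_0^\infty y\left[\int\bigl(|w\,\cL\phi|+|\phi_yw_y|\bigr)d\mu+\int|\delta\phi\,\delta w|\,d\nu\right]dy .
$$
Here $|w|\leq1+u$, $|w_y|\leq|v_y|+y|v_{yy}|$ and $|\delta w|\leq|\delta v|+y|\delta v_y|$. The integral is thus
$O(m)$ by \eqref{eq:cutoff}, Lemma~\ref{lem:cacc} and Cauchy--Schwarz.

The fourth term vanishes when $w=v$. When $w=yv_y$, we have $\cL w=2v_{yy}$. Hardy's inequality and
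Lemma~\ref{lem:cacc} give
$$
 \int_0^\infty\|Z\|_2^2\,\frac{dy}{y^3}\leq\int_0^\infty\|z\|_2^2\,\frac{dy}y
 =\int_0^\infty y\|\phi v_y\|_2^2\,dy\lesssim m .
$$
Using Lemma~\ref{lem:cacc} once more,
$$
 \int_0^\infty|\langle\phi v_{yy},Z\rangle|\,dy
 \lesssim m^{1/2}\Bigl(\int_0^\infty y^3\|\phi v_{yy}\|_2^2\,dy\Bigr)^{1/2}\lesssim m .
$$
\end{proof}

\section{The commutator of an elementary generator}\label{sec:bounded}

In this section $L$ is elementary and $b$ is a bounded real function with $\|K_b\|_2\leq1$. On edges we write
$$
 \ell=|\delta b|,\qquad a\wedge c=ac^+-a^+c=a\,\delta c-c\,\delta a .
$$
The quantity $a\wedge c$ vanishes on edges with an endpoint at $\dagger$.

Let $f,g\in L^2$ be real, with Poisson extensions $u$ and $v$. Since $[L,b]=D[D,b]+[D,b]D$, the $y$-derivative of
$\langle[D,b]u,v\rangle$ is $-\langle[L,b]u,v\rangle$. By \eqref{eq:form},
$$
 \langle[D,b]f,g\rangle=\int_0^\infty\langle[L,b]u,v\rangle\,dy
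 =\frac12\int\delta b\int_0^\infty u\wedge v\,dy\,d\nu .
$$
We split the inner integral at the height $\ell$, and define
$$
 S(f,g)=\frac12\int\delta b\int_\ell^\infty u\wedge v\,dy\,d\nu .
$$
This bilinear form is antisymmetric. By the exponential decay of $P_y$, it is absolutely convergent and continuous on
$L^2\times L^2$. On $(0,\ell)$ we bound $u$ and $v$ by their maximal functions. Then \eqref{eq:Kkernel} gives
\begin{equation}\label{eq:split}
 \bigl|\langle[D,b]f,g\rangle-S(f,g)\bigr|\leq2\langle K_bP^*f,P^*g\rangle .
\end{equation}
It remains to estimate $S$.

\subsection{Orientation of the edges}

The weight in the next proof comes from the iteration of Rubio de Francia \cite{Rubio}.

\begin{lemma}\label{lem:orient}
There is a measure $\tau\leq\nu$ on $X\times X$ with the following properties. For every symmetric $\nu$-integrable
function $\Phi$ on $X\times X$, we have $\int\Phi\,d\tau=\frac12\int_{X\times X}\Phi\,d\nu$. For every $a\geq0$,
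\begin{equation}\label{eq:orient}
 \int\ell^2a(x)\,d\tau(x,x^+)\leq4\int a\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Choose $h_0>0$ in $L^2$, and let $h=\sum_{n\geq0}2^{-n}K_b^nh_0$. Then $0<h<\infty$ almost everywhere, and
$K_bh\leq2h$. Put
$$
 d\tau=\frac{h^+}{h+h^+}\,d\nu .
$$
The densities of an edge and of its reverse add up to one, which gives the first property. The second follows from
$$
 \int_X\ell^2\frac{h^+}{h+h^+}\,q(x,dx^+)\leq\frac{2K_bh(x)}{h(x)}\leq4 .
$$
\end{proof}

Note that \eqref{eq:orient} applies only to functions of the first endpoint. This dictates the form of the product
rules used next.

\subsection{The contribution of one level}

\begin{proposition}\label{prop:level}
Let $u$, $v$, $m$ and $\phi=\beta(u)$ be as in Section~\ref{sec:level}, and assume \eqref{eq:H}. Then
$$
 \left|\int\delta b\int_\ell^\infty\phi\wedge v\,dy\,d\tau\right|\lesssim m .
$$
\end{proposition}

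\begin{proof}
Edges with $\ell=0$ may be ignored. Let $\Omega=\{P^*f>\frac12\}$. By \eqref{eq:weak} and \eqref{eq:orient},
\begin{equation}\label{eq:shadow}
 \int_{\{x\in\Omega\}}\ell^2\,d\tau\leq4\mu(\Omega)\lesssim m .
\end{equation}

Suppose first that $x\notin\Omega$. Then $u(x,y)\leq\frac12$ for all $y$, so $\phi\wedge v=-\phi^+v$. By \eqref{eq:H}
and \eqref{eq:cross}, $|\phi\wedge v|\lesssim Q(u,u^+)$. Since $\ell\leq y$ in the range of integration, these edges
contribute $O(m)$ by \eqref{eq:budget}.

For the edges with $x\in\Omega$ we use two consequences of \eqref{eq:product}:
$$
 \phi\wedge v=2\phi\,\delta v-\delta(\phi v)+\delta\phi\,\delta v,\qquad
 \phi\,\delta v_y=\delta(\phi v_y)-v_y\,\delta\phi-\delta\phi\,\delta v_y .
$$
Factors that carry no $\delta$ are evaluated at $x$. An integration by parts gives
$$
 \int_\ell^\infty\phi\,\delta v\,dy=-\int_\ell^\infty(y-\ell)\bigl(\phi_y\,\delta v+\phi\,\delta v_y\bigr)dy .
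$$
Hence $\int_\ell^\infty\phi\wedge v\,dy=I_1+I_2+I_3$, where
\begin{align*}
 I_1&=\int_\ell^\infty\delta\phi\,\bigl(\delta v+2(y-\ell)\,\delta v_y\bigr)\,dy,\\
 I_2&=2\int_\ell^\infty(y-\ell)\bigl(v_y\,\delta\phi-\phi_y\,\delta v\bigr)\,dy,\\
 I_3&=-\int_\ell^\infty\bigl(\delta(\phi v)+2(y-\ell)\,\delta(\phi v_y)\bigr)\,dy .
\end{align*}
We show that $\int_{\{x\in\Omega\}}\ell\,|I_j|\,d\tau\lesssim m$ for $j=1,2,3$.

\smallskip\noindent\emph{The term $I_1$.}
Since $\ell\leq y$,
$$
 \ell\,|I_1|\lesssim\int_0^\infty\Bigl[y(\delta\phi)^2+\one_{N_y}\bigl(y(\delta v)^2+y^3(\delta v_y)^2\bigr)\Bigr]dy .
$$
The required bound follows from \eqref{eq:cutoff} and Lemma~\ref{lem:cacc}, because $\tau\leq\nu$.

\smallskip\noindent\emph{The term $I_2$.}
Let $y\geq\ell$. If $\phi_y(x,y)\ne0$, the edge lies in $N_y$. Thus
$$
 \ell y\,|\phi_y\,\delta v|\leq\ell^2y\phi_y^2+\one_{N_y}\,y(\delta v)^2 .
$$
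If $x\notin X_y$ and $\delta\phi\ne0$, then $u^+\in[1,4]$. In that case \eqref{eq:H} and \eqref{eq:cross} give
$y|v_y|\lesssim Q(u,u^+)$. Therefore, in all cases,
$$
 \ell y\,|v_y\,\delta\phi|\lesssim\ell^2\one_{X_y}(x)\,yv_y^2+y(\delta\phi)^2+yQ(u,u^+).
$$
In the two terms that contain $\ell^2$, the other factors depend only on $x$ and $y$, so \eqref{eq:orient} applies to
them. All five terms then contribute $O(m)$, by Lemmas~\ref{lem:budget} and~\ref{lem:cacc}.

\smallskip\noindent\emph{The term $I_3$.}
With the notation of Lemma~\ref{lem:primitive}, we have $I_3=-\delta F_0-2\,\delta F_1+r$, where
$$
 r=\int_0^\ell\delta(\phi v)\,dy+2\int_0^\infty\min(y,\ell)\,\delta(\phi v_y)\,dy .
$$
Use \eqref{eq:sup} on $(0,\ell)$ and Cauchy--Schwarz on $(\ell,\infty)$. This gives
$$
 r^2\lesssim\ell^2+\int_0^\infty y^3\bigl(\delta(\phi v_y)\bigr)^2dy .
$$
By \eqref{eq:product} and \eqref{eq:H},
$$
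 y^3\bigl(\delta(\phi v_y)\bigr)^2\lesssim\one_{N_y}\,y^3(\delta v_y)^2+y(1+u+u^+)(\delta\phi)^2 .
$$
So \eqref{eq:shadow}, \eqref{eq:cutoff} and Lemma~\ref{lem:cacc} imply $\int_{\{x\in\Omega\}}r^2d\tau\lesssim m$. By
Lemma~\ref{lem:primitive}, $\int(\delta F_j)^2d\tau\leq2\E(F_j)\lesssim m$ for $j=0,1$. Hence
$\int_{\{x\in\Omega\}}I_3^2\,d\tau\lesssim m$. Cauchy--Schwarz and \eqref{eq:shadow} complete the proof.
\end{proof}

\subsection{Summation over the levels}

\begin{lemma}\label{lem:restricted}
If $0<\mu(E_1)\leq\mu(E_2)<\infty$, then
$$
 |S(\one_{E_1},\one_{E_2})|\lesssim\mu(E_1)\Bigl(1+\log\frac{\mu(E_2)}{\mu(E_1)}\Bigr).
$$
\end{lemma}

\begin{proof}
Put $A=\mu(E_2)/\mu(E_1)$, $f=A\one_{E_1}+\one_{E_2}$ and $g=\one_{E_2}$. Since $S$ is antisymmetric,
$S(f,g)=A\,S(\one_{E_1},\one_{E_2})$. We have $\|f\|_1=2A\mu(E_1)$, and the Poisson extensions satisfy $u\leq2A$ and
$0\leq v\leq\min(1,u)$. Let $c_k=\sqrt3\min(1,2^{k/2})$. By \eqref{eq:vertical},
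$$
 v^2+y^2v_y^2\leq3\min(1,u)\leq c_k^2\,(1+2^{-k}u),\qquad k\in\mathbb Z .
$$
So the pair $(2^{-k}u,\,v/c_k)$ satisfies \eqref{eq:H}, with $m=2^{-k}\|f\|_1$. By \eqref{eq:partition},
Lemma~\ref{lem:orient} and dominated convergence,
$$
 S(f,g)=\sum_{2^k\leq2A}2^kc_k\int\delta b\int_\ell^\infty\beta(2^{-k}u)\wedge\frac v{c_k}\,dy\,d\tau .
$$
Proposition~\ref{prop:level} now yields
$$
 |S(f,g)|\lesssim\|f\|_1\sum_{2^k\leq2A}c_k\lesssim A\mu(E_1)(1+\log A).
$$
\end{proof}

\begin{proposition}\label{prop:elementary}
Let $L$ be elementary, let $\|K_b\|_2\leq1$, and let $1<p<\infty$. For real $f\in L^2\cap L^p$ and
$g\in L^2\cap L^{p'}$,
$$
 |\langle[D,b]f,g\rangle|\leq C\,pp'\,\|f\|_p\|g\|_{p'}+2\langle K_bP^*f,P^*g\rangle .
$$
\end{proposition}

\begin{proof}
For $0<a\leq c$ we have $\int_0^a\int_0^c\max(s,t)^{-1}dt\,ds=2a+a\log(c/a)$. Lemma~\ref{lem:restricted} and
antisymmetry therefore give
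$$
 |S(\one_{E_1},\one_{E_2})|\lesssim\int_0^{\mu(E_1)}\!\!\int_0^{\mu(E_2)}\frac{dt\,ds}{\max(s,t)}
$$
for any two sets of finite measure. Let $f$ and $g$ be nonnegative integrable simple functions, with decreasing
rearrangements $f^\downarrow$ and $g^\downarrow$. Write each as a positive combination of the indicators of its
superlevel sets. Then
$$
 |S(f,g)|\lesssim\int_0^\infty\!\!\int_0^\infty\frac{f^\downarrow(s)g^\downarrow(t)}{\max(s,t)}\,dt\,ds
 \leq(p+p')\|f\|_p\|g\|_{p'} .
$$
The last step is Hardy's inequality, applied on $\{s<t\}$ and on $\{t<s\}$. Note that $p+p'=pp'$. Splitting into
positive and negative parts and using the $L^2$ continuity of $S$, we extend this bound to the stated $f$ and $g$.
The proposition follows from \eqref{eq:split}.
\end{proof}

\section{General generators}\label{sec:main}

\subsection{Markov generators}

\begin{proof}[Proof of Theorem~\ref{thm:Lp}]
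By homogeneity in $b$, it suffices to prove the bound $Cpp'$ when $\|K_b\|_p\leq\frac12$. Lemmas~\ref{lem:interp}
and~\ref{lem:yosida} then give $\|K_b^\lambda\|_2\leq1$, so Proposition~\ref{prop:elementary} applies to $L_\lambda$.

The Poisson semigroup of $L_\lambda$ is a power series in $\lambda J_\lambda$, with nonnegative coefficients of sum at
most one. Each power of $\lambda J_\lambda$ is an average of the operators $e^{-tL}$, $t\geq0$. Hence the Poisson
maximal operator of $L_\lambda$ is dominated by the maximal operator $\M$ of $L$, which does not depend on $\lambda$.
For real $f\in\F\cap L^p$ and $g\in L^2\cap L^{p'}$ we obtain
$$
 |\langle[L_\lambda^{1/2},b]f,g\rangle|\leq C\,pp'\,\|f\|_p\|g\|_{p'}+2\langle K_b^\lambda\M f,\M g\rangle .
$$
Let $\lambda\to\infty$. By \eqref{eq:conv}, the left side tends to $|\langle[D,b]f,g\rangle|$. Since $\M f$ and $\M g$
belong to $L^2$, Lemma~\ref{lem:yosida} shows that the last term tends to $2\langle K_b\M f,\M g\rangle$. This is at
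most $pp'\|f\|_p\|g\|_{p'}$, by Lemma~\ref{lem:interp} and \eqref{eq:max}. Taking the supremum over $g$ proves the
theorem for real $f$. For complex $f$ we treat the real and imaginary parts separately.
\end{proof}

\subsection{Positive generators}

Both halves of Theorem~\ref{thm:L2} use the classical ground state transform. For the upper bound, a positive
supersolution turns a positive generator into a Markov generator. For the lower bound, we choose the potential so that
a prescribed positive function is almost a ground state.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:L2}]
By the Trotter product formula, $L+V$ is a positive generator. It has the same space $\F$ and the same form $K_b$ as
$L$. We may therefore assume that $V=0$ and $\|K_b\|_2\leq\frac12$.

The operator $\Pi_\lambda$ of \eqref{eq:yosida} preserves positivity, and its norm on $L^2$ is less than one. Choose
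$\rho$ with $\|\Pi_\lambda\|<\rho<1$ and a function $h_0>0$ in $L^2$. Then $h=\sum_{n\geq0}\rho^{-n}\Pi_\lambda^nh_0$
satisfies $h>0$ and $\Pi_\lambda h\leq\rho h$. Multiplication by $h$ is a unitary map from $L^2(h^2\mu)$ onto
$L^2(\mu)$, and it commutes with $b$. The operator $h^{-1}L_\lambda h$ is elementary on $(X,h^2\mu)$. Its double
commutator is unitarily equivalent to $K_b^\lambda$, and so has norm at most one by Lemma~\ref{lem:yosida}.

Proposition~\ref{prop:elementary} and \eqref{eq:max}, applied on $(X,h^2\mu)$ with $p=2$, now give
$\|[L_\lambda^{1/2},b]\|_{L^2\to L^2}\leq C$. Let $\lambda\to\infty$ and use \eqref{eq:conv}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:L2}]
Let $M$ be the supremum in the statement, and assume that it is finite. The resolvent $J_\lambda$ is symmetric,
injective and positivity preserving, so it maps strictly positive functions to strictly positive functions. In
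particular, $\F$ contains strictly positive functions. Let $f$ be one of them, and put
$$
 \varphi=J_\lambda f,\qquad W_n=\min(f/\varphi,\,n),\qquad V_n=\lambda-W_n .
$$
The symmetric positivity preserving operator $W_n^{1/2}J_\lambda W_n^{1/2}$ maps the strictly positive function
$W_n^{1/2}\varphi$ to a function no larger than $W_n^{1/2}\varphi$. By Schur's test, its norm is at most one. This
means that $W_n\leq\lambda+L$, that is, $L+V_n\geq0$.

Let $D_n=(L+V_n)^{1/2}$. By dominated convergence, $(L+V_n)\varphi=f-W_n\varphi\to0$ in $L^2$. Hence
$\|D_n\varphi\|_2\to0$. Since $L+V_n$ has the same double commutator as $L$,
$$
 \|D_n(b\varphi)\|_2^2=K_b(\varphi,\varphi)+\langle(L+V_n)\varphi,b^2\varphi\rangle\longrightarrow K_b(\varphi,\varphi).
$$
It follows that
$$
 K_b(\varphi,\varphi)=\lim_{n\to\infty}\|[D_n,b]\varphi\|_2^2\leq M^2\|\varphi\|_2^2 .
$$

As $\lambda\to\infty$, we have $\lambda\varphi\to f$ in $\F$. Thus $K_b(f,f)\leq M^2\|f\|_2^2$ for every strictly
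positive $f\in\F$, and by continuity for every nonnegative $f\in\F$. For general $f\in\F$, \eqref{eq:Kconv} and the
positivity of $K_b^\lambda$ give
$$
 |K_b(f,f)|\leq K_b(|f|,|f|)\leq M^2\|f\|_2^2 .
$$
Since $K_b$ is a symmetric form, $\|K_b\|_2\leq M^2$.
\end{proof}

\section{The Dunkl Laplacian and magnetic perturbations}\label{sec:appl}

\subsection{The Dunkl commutator}

\begin{proof}[Proof of Corollary~\ref{cor:dunkl}]
The Dunkl heat kernel is symmetric, positive and of total mass one \cite{Rosler}, so $L=-\Delta_\kappa$ is a Markov
generator on $(\R^N,d\omega)$. The space $C_c^\infty(\R^N)$ is a core for $D$ \cite[Section~3]{HLLSW}. For real $f$ in
this space, the identity $\Gamma_\kappa(f)=\frac12\Delta_\kappa(f^2)-f\Delta_\kappa f$ gives
\begin{equation}\label{eq:dunkl-form}
 \E(f)=\int\Gamma_\kappa(f)\,d\omega .
\end{equation}
Since $\|x-\sigma_\alpha x\|^2=2\langle\alpha,x\rangle^2$, every real Lipschitz function satisfies
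$$
 \Gamma_\kappa(f)\leq\Bigl(1+\sum_{\alpha\in R}\kappa(\alpha)\Bigr)\Lip(f)^2 .
$$
If $f$ is $G$-invariant, then $\Gamma_\kappa(f)=|\nabla f|^2$. By mollification and dominated convergence, compactly
supported Lipschitz functions belong to $\F$ and satisfy \eqref{eq:dunkl-form}.

Suppose first that $b$ is bounded. The pointwise inequality
$$
 \Gamma_\kappa(bf)^{1/2}\leq\|b\|_\infty\Gamma_\kappa(f)^{1/2}+|f|\,\Gamma_\kappa(b)^{1/2}
$$
shows that $b$ is a symbol. Substituting \eqref{eq:dunkl-form} into \eqref{eq:K}, we find
$$
 K_bf(x)=|\nabla b(x)|^2f(x)+\frac12\sum_{\alpha\in R}\kappa(\alpha)
 \frac{(b(x)-b(\sigma_\alpha x))^2}{\langle\alpha,x\rangle^2}\,f(\sigma_\alpha x).
$$
This operator is symmetric and positivity preserving, and $K_b1=\Gamma_\kappa(b)$. By Schur's test,
$\|K_b\|_p\leq\|\Gamma_\kappa(b)\|_\infty$. If $V\geq0$, then $L+V$ is a Markov generator and Theorem~\ref{thm:Lp}
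applies. If only $L+V\geq0$, then Theorem~\ref{thm:L2} applies.

For unbounded $b$, the commutator is understood as the form
$$
 \langle bf,(L+V)^{1/2}g\rangle-\langle(L+V)^{1/2}f,bg\rangle,\qquad f,g\in C_c^\infty(\R^N).
$$
For fixed $f$ and $g$, its value does not change when $b$ is replaced by $\max(-n,\min(b,n))$ with $n$ large. This
truncation does not increase $\Gamma_\kappa(b)$, so the bounded case applies.
\end{proof}

\subsection{Magnetic perturbations}

\begin{proof}[Proof of Corollary~\ref{cor:magnetic}]
Let $n$ be the size of $A$. Choose a real antisymmetric matrix $\zeta$ with $A_{jk}=-|A_{jk}|e^{i\zeta_{jk}}$ for
$j\ne k$. On $\{1,\dots,n\}\times\R^2$ consider the bounded self-adjoint operator
$$
 Lf(j,s,t)=A_{jj}f(j,s,t)-\sum_{k\ne j}|A_{jk}|\,f(k,s+\zeta_{jk},t+\theta_{jk}).
$$
It is the Fourier multiplier by the matrix $A(\xi,\eta)$ with diagonal entries $A_{jj}$ and off-diagonal entries
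$-|A_{jk}|e^{i(\xi\zeta_{jk}+\eta\theta_{jk})}$. In particular, $A(1,0)=A$ and $A(1,1)=A^\theta$. For
$z\in\mathbb C^n$, let $|z|$ be the vector with entries $|z_j|$. Then
$$
 \langle A(\xi,\eta)z,z\rangle\geq\langle A^\circ|z|,|z|\rangle\geq0 .
$$
Hence $L\geq0$. The off-diagonal part of $-L$ preserves positivity, so $L$ is a positive generator.

Let $M^2=\|(\theta_{jk}^2|A_{jk}|)_{j,k}\|$ and $b_r(j,s,t)=\max(-r,\min(t,r))$. Then
$$
 |K_{b_r}f(j,s,t)|\leq\frac12\sum_k\theta_{jk}^2|A_{jk}|\,|f(k,s+\zeta_{jk},t+\theta_{jk})|,
$$
so $\|K_{b_r}\|_2\leq M^2$. By Theorem~\ref{thm:L2},
\begin{equation}\label{eq:gauge}
 \|e^{-ib_r}De^{ib_r}-D\|=\Bigl\|\int_0^1e^{-iab_r}[D,b_r]e^{iab_r}\,da\Bigr\|\leq CM .
\end{equation}
As $r\to\infty$, the operator on the left converges strongly to the Fourier multiplier by
$A(\xi,\eta+1)^{1/2}-A(\xi,\eta)^{1/2}$. This matrix function is continuous, so its norm is at most $CM$ at every
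point. Take $(\xi,\eta)=(1,0)$.
\end{proof}

\section{Why the hypotheses cannot be dropped}\label{sec:sharp}

\subsection{Positivity}

\begin{proposition}
There is no constant $C$ such that $\|[L^{1/2},b]\|_{L^2\to L^2}\leq C\|K_b\|_2^{1/2}$ for all self-adjoint operators
$L\geq0$ and all symbols $b$.
\end{proposition}

\begin{proof}
Let $A$ and $B$ be Hermitian $n\times n$ matrices with $\|B\|\leq1$, and let $L=(A-iB\frac d{dx})^2$ on
$L^2(\R\times\{1,\dots,n\})$. Then $L^{1/2}$ is the Fourier multiplier by $|A+\xi B|$. The truncation $b_r$ of the
coordinate $x$ is a symbol, and $K_{b_r}=(b_r')^2B^2$ has norm at most one. If the inequality held, the argument
following \eqref{eq:gauge} would give $\bigl\||A+B|-|A|\bigr\|\leq C$ for all such $A$ and $B$ and all $n$. This is
impossible, since the absolute value on Hermitian matrices is not Lipschitz in operator norm uniformly in the size
\cite{Kato,Davies}.
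\end{proof}

\subsection{The endpoint}

\begin{proposition}\label{prop:weak}
For every $n\geq1$ there are a Markov generator on a probability space with $n+1$ points, a symbol $b$ with
$\Gamma(b)\leq\frac32$, and a function $f$ with $\|f\|_1=1$, such that $[L^{1/2},b]f\gtrsim\sqrt n$ on a set of measure
at least $\frac12$.
\end{proposition}

\begin{proof}
Let $X=\{0,\dots,n\}$ and $\mu\{j\}=2^j/(2^{n+1}-1)$. Let $e^{-tL}$ be the semigroup of the chain that moves one step
up at rate $2$ and one step down at rate $1$, when these moves are possible. It is symmetric with respect to $\mu$. The
eigenvalue $0$ of $L$ is simple, and the other eigenvalues are $3-2\sqrt2\cos\frac{k\pi}{n+1}$, $1\leq k\leq n$. Take
$b(j)=j$ and $f=\one_{\{0\}}/\mu\{0\}$. Then $\Gamma(b)\leq\frac32$ and $\mu\{n\}\geq\frac12$. By the spectral gap,
$$
 |e^{-tL}f(n)-1|\leq\mu\{n\}^{-1/2}e^{-(3-2\sqrt2)t}\|f\|_2\leq2^{1+n/2}e^{-(3-2\sqrt2)t}.
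$$
Thus $e^{-tL}f(n)\geq\frac12$ for $t\geq Cn$. Since $bf=0$ and $f(n)=0$, the formula
$D=\frac1{2\sqrt\pi}\int_0^\infty(I-e^{-tL})\,t^{-3/2}dt$ gives
$$
 [D,b]f(n)=\frac n{2\sqrt\pi}\int_0^\infty e^{-tL}f(n)\,\frac{dt}{t^{3/2}}\gtrsim\sqrt n .
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{BouleauHirsch}
N.~Bouleau and F.~Hirsch, \emph{Dirichlet Forms and Analysis on Wiener Space}, de Gruyter, Berlin, 1991.

\bibitem{Calderon}
A.~P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{53} (1965),
1092--1099.

\bibitem{CJLL}
R.~Chen, R.~Jiang, B.~Li and H.-Q. Li, \emph{The Coulhon--Duong conjecture for the Riesz transform on complete
Riemannian manifolds}, arXiv:2609.23503.

\bibitem{ChenDingHofmann}
Y.~Chen, Y.~Ding and S.~Hofmann, \emph{The commutator of the Kato square root for second order elliptic operators on
$\R^n$}, Acta Math. Sin. (Engl. Ser.) \textbf{32} (2016), 1121--1144.

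\bibitem{CMM}
R.~R. Coifman, A.~McIntosh and Y.~Meyer, \emph{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour
les courbes lipschitziennes}, Ann. of Math. (2) \textbf{116} (1982), 361--387.

\bibitem{DavidJourne}
G.~David and J.-L. Journ\'e, \emph{A boundedness criterion for generalized Calder\'on--Zygmund operators}, Ann. of
Math. (2) \textbf{120} (1984), 371--397.

\bibitem{Davies}
E.~B. Davies, \emph{Lipschitz continuity of functions of operators in the Schatten classes}, J. London Math. Soc. (2)
\textbf{37} (1988), 148--157.

\bibitem{DEmilioWick}
F.~D'Emilio and B.~D. Wick, \emph{Martingale transforms and compensated Bellman estimates for Dunkl Riesz transforms},
arXiv:2609.12117.

\bibitem{DunfordSchwartz}
N.~Dunford and J.~T. Schwartz, \emph{Linear Operators, Part I}, Interscience, New York, 1958.

\bibitem{Glaeser}
G.~Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier (Grenoble) \textbf{13} (1963),
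203--210.

\bibitem{HLLSW}
Y.~Han, M.-Y. Lee, J.~Li, E.~Sawyer and L.~Wu, \emph{Calder\'on-type commutators and chamber lifting in the Dunkl
setting}, arXiv:2605.25808.

\bibitem{Hejna}
A.~Hejna, \emph{Dimension-free $L^p$-estimates for vectors of Riesz transforms in the rational Dunkl setting}, Math.
Ann. \textbf{386} (2023), 1495--1527.

\bibitem{Kato}
T.~Kato, \emph{Continuity of the map $S\mapsto|S|$ for linear operators}, Proc. Japan Acad. \textbf{49} (1973),
157--160.

\bibitem{LenzmannSchikorra}
E.~Lenzmann and A.~Schikorra, \emph{Sharp commutator estimates via harmonic extensions}, Nonlinear Anal. \textbf{193}
(2020), 111375.

\bibitem{McIntosh}
A.~McIntosh, \emph{Counterexample to a question on commutators}, Proc. Amer. Math. Soc. \textbf{29} (1971), 337--340.

\bibitem{Murray}
M.~A.~M. Murray, \emph{Commutators with fractional differentiation and BMO Sobolev spaces}, Indiana Univ. Math. J.
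\textbf{34} (1985), 205--215.

\bibitem{OSS}
Y.~Ouyang, D.~Spector and C.~B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz
transform on $\R^n$}, arXiv:2608.18068.

\bibitem{Rosler}
M.~R\"osler, \emph{Generalized Hermite polynomials and the heat equation for Dunkl operators}, Comm. Math. Phys.
\textbf{192} (1998), 519--542.

\bibitem{Rubio}
J.~L. Rubio de Francia, \emph{Factorization theory and $A_p$ weights}, Amer. J. Math. \textbf{106} (1984), 533--547.

\bibitem{Stein}
E.~M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Ann. of Math. Stud.
\textbf{63}, Princeton Univ. Press, 1970.

\bibitem{Wang}
Z.~Wang, \emph{Endpoint Riesz transforms on normalized graphs}, arXiv:2609.28531.

\bibitem{Wente}
H.~C. Wente, \emph{An existence theorem for surfaces of constant mean curvature}, J. Math. Anal. Appl. \textbf{26}
(1969), 318--344.

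\end{thebibliography}

\end{document}
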